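\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}_{\mathrm m}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}

\title[Siegel and Picard type theorems]{Siegel and Picard type theorems for
complements of divisors in subgeneral position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider $q$ effective divisors on a projective variety of dimension $n$, at
most $m$ of which pass through any point. Levin conjectured that integral
points and entire curves in their complement are degenerate if the divisors
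have Iitaka dimension at least $\kappa$ and $q>m+m/\kappa$. We prove two
results on this problem. The first is that $q>m\sqrt{8n}$ always forces
degeneracy, and forces finiteness of integral points if the divisors are
ample. Earlier bounds in this generality were of order $mn$. The second is
that the conjecture is false whenever $2\le\kappa<m$. There are toric
counterexamples with $q=2m-\kappa+1$, and this number is optimal among
complements dominated by a torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety of dimension $n\ge1$, defined over a number
field $k$ or over $k=\C$. Varieties are always geometrically integral. Let
$D=D_1+\cdots+D_q$ be a sum of effective Cartier divisors on $X$. We say that
$D_1,\dots,D_q$ are in \emph{$m$-subgeneral position} if no point of $X$ lies
on more than $m$ of them. In particular, they may have common components. We
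write $\kappa(D_i)$ for the Iitaka dimension of $D_i$, computed on the
normalization of $X$.

If $k$ is a number field, $X\setminus D$ is called \emph{arithmetically
quasi-hyperbolic} if there is a proper closed subset $Z\subset X$ such that
$R\setminus Z$ is finite for every number field $k'\supset k$, every finite
set $S$ of places of $k'$ containing the archimedean ones, and every set
$R\subset X(k')$ of $(D,S)$-integral points. It is called \emph{arithmetically
hyperbolic} if one may take $Z=\emptyset$. If $k=\C$, it is called \emph{Brody
quasi-hyperbolic} if all nonconstant holomorphic maps $\C\to X\setminus D$ have
their images in one proper closed subset.

For $n=m=1$, the theorems of Siegel and Picard give these properties as soon
as $q>2$. In 2009, A. Levin proposed the following extension, which he named
the Main Siegel-type and Picard-type Conjectures.

\vskip0.2cm\noindent
\textbf{Conjecture A} (cf. \cite[Conjectures 5.1A and 5.1B]{Le}). {\it Let
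$D_1,\dots,D_q$ be in $m$-subgeneral position, with
$\kappa(D_i)\ge\kappa>0$ for all $i$. If
$$q>m+\frac m\kappa,$$
then $X\setminus D$ has no Zariski dense set of integral points (if $k$ is a
number field) and no Zariski dense entire curve (if $k=\C$).}

\vskip0.2cm
He also conjectured that $X\setminus D$ is arithmetically hyperbolic if the
$D_i$ are ample and $q>2m$ \cite[Conjecture 5.4A]{Le}. Developing the method of
P. Corvaja and U. Zannier \cite{CZ02,CZ04}, he proved the following.

\vskip0.2cm\noindent
\textbf{Theorem B} (cf. \cite[Section 6]{Le}). {\it Let $D_1,\dots,D_q$ be in
$m$-subgeneral position, with $q>2mn$. If the $D_i$ are big, then
$X\setminus D$ is arithmetically, respectively Brody, quasi-hyperbolic. If
they are ample and $k$ is a number field, then $X\setminus D$ is arithmetically
hyperbolic. In the latter case, every set of integral points of degree at most
$d$ over $k$ is finite if $q>2d^2mn$.}

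\vskip0.2cm
For $n\ge2$, P. Autissier \cite{Au09} showed that $q\ge mn$ suffices for
quasi-hyperbolicity under additional hypotheses of positivity and of pairwise
proper intersection. Later he obtained a much stronger result for divisors in
general position, that is, when any $j\le n+1$ of them meet in codimension at
least $j$.

\vskip0.2cm\noindent
\textbf{Theorem C} (cf. \cite{Au11}). {\it Let $X$ be Cohen--Macaulay of
dimension $n\ge2$ over a number field, and let $D_1,\dots,D_q$ be ample and in
general position. If $q\ge2n$, then $X\setminus D$ is arithmetically
quasi-hyperbolic.}

\vskip0.2cm
However, general position is lost on restriction to a subvariety, so Theorem C
does not give finiteness. For the finiteness of integral points outside ample
divisors in general position, the bound recorded by G. Heier and A. Levin
\cite{HL} is $q\ge2n^2$. Other bounds, due to Vojta \cite{Vo87}, to Noguchi and
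Winkelmann \cite{NW} and to Heier and Levin \cite{HL}, involve the rank of the
group, or the number of generators of a cone, containing the classes of the
$D_i$. These quantities are not controlled by $m$ and $n$. As far as we know,
no bound of smaller order than $mn$ was available for arbitrary divisors in
$m$-subgeneral position.

In this paper we replace the factor $n$ by one of order $\sqrt n$, and we
disprove Conjecture A. Put
$$\theta(n)=n\sqrt{\frac{8}{n+1}}<\sqrt{8n}.$$
This is an increasing function of $n$. Our first result is the following.

\begin{theorem}\label{T1}
Let $D_1,\dots,D_q$ be effective Cartier divisors in $m$-subgeneral position on
a projective variety $X$ of dimension $n$, and let $D$ be their sum. Assume
that
$$q>\theta(n)\,m .$$
\begin{itemize}
\item[(a)] If $\kappa(D_i)>0$ for all $i$, then $X\setminus D$ has no Zariski
dense set of integral points over any number field, respectively no Zariski
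dense entire curve.
\item[(b)] If all $D_i$ are big, then $X\setminus D$ is arithmetically,
respectively Brody, quasi-hyperbolic.
\item[(c)] If all $D_i$ are ample and $k$ is a number field, then
$X\setminus D$ is arithmetically hyperbolic.
\end{itemize}
\end{theorem}

Since $\theta(1)=2$, the theorem is sharp for curves. We have $\theta(n)<2n$
for $n\ge2$ and $\theta(n)<n$ for $n\ge8$. Hence it improves Theorem B in
every dimension $n\ge2$, and it passes the bound $mn$ from dimension $8$ on.
For ample divisors in general position, it lowers the number needed for
finiteness from $2n^2$ to the first integer above $n\theta(n)$, where
$n\theta(n)<\sqrt8\,n^{3/2}$. Using symmetric powers, we also improve the last
part of Theorem B.

\begin{corollary}\label{C1}
Let $D_1,\dots,D_q$ be ample and in $m$-subgeneral position over a number field
$k$. If $q>dm\,\theta(dn)$, in particular if $q\ge\sqrt8\,d^{3/2}m\sqrt n$,
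then every set of $(D,S)$-integral points of degree at most $d$ over $k$ is
finite.
\end{corollary}

One step of the proof resembles an idea of S. D. Quang \cite[Lemma 3.1]{Qu}. To avoid
Nochka weights in the second main theorem, he orders the given forms by their
size at a point and replaces them by linear combinations of triangular shape.
The free coefficients put the new forms in general position, while the
triangular shape preserves the estimates. We apply a similar replacement to a basis
of a large space of rational functions. We use the free coefficients for
another purpose, namely to make each combination divisible by a high power of a
function which is large at the point (Lemma \ref{L1}). The space is attached to
the \emph{maximum} of the polar divisors, rather than to a weighted sum as in
\cite{Le,Au09}. The position hypothesis can then be used twice, once in an
intersection number and once at each place. This is the source of the square
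root.

Our second result shows that the dependence on $\kappa$ in Conjecture A is
incorrect.

\begin{theorem}\label{T2}
Let $1\le\kappa\le m$.
\begin{itemize}
\item[(a)] For every $n\ge\kappa$ there are a smooth projective toric variety
$X$ of dimension $n$ over $\Q$ and $q=2m-\kappa+1$ base point free effective
divisors $D_i$ in $m$-subgeneral position, with $\kappa(D_i)=\kappa$, such that
$X\setminus D\supset\G^n$. In particular, $X\setminus D$ has a Zariski dense
set of integral points and a Zariski dense entire curve.
\item[(b)] Conversely, let $D_1,\dots,D_q$ be in $m$-subgeneral position on a
complex projective variety $X$, with $\kappa(D_i)\ge\kappa$. If there is a
dominant morphism from a torus to $X\setminus D$, then $q\le2m-\kappa+1$.
\end{itemize}
\end{theorem}

Since
$$(2m-\kappa+1)-\Bigl(m+\frac m\kappa\Bigr)=\frac{(\kappa-1)(m-\kappa)}{\kappa},$$
both forms of Conjecture A fail whenever $2\le\kappa<m$, already for big and
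nef divisors. The smallest case consists of five divisors on a surface, at most
three through a point. Note that $2m-\kappa+1$ has the form of the constant in
the Cartan--Nochka theorem.

We do not settle the case $\kappa=1$ of Conjecture A, nor the arithmetic
conjecture for ample divisors. In both the expected bound is $q>2m$, and
Theorem \ref{T1} reaches it only up to a factor less than $\sqrt{2n}$.

\section{Basic notions and auxiliary results}

We treat integral points and entire curves together. In this section $X$ is
normal and $K=k(X)$.

\vskip0.2cm\noindent
{\bf 2.1 Integral points.} Let $k'\supset k$ be a number field, and let $S$ be
a finite set of places of $k'$ containing the archimedean ones. A set $R$ of
algebraic points of $X\setminus D$ is \emph{$(D,S)$-integral} if, for a global
Weil function of $D$, one has $\lambda_{D,v}\le c_v$ at all conjugates of the
points of $R$ for all $v\notin S$, where $c_v=0$ for almost all $v$. This
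notion is compatible with pull-back. If $f$ is regular on $X\setminus D$, then
a fixed nonzero multiple of $f$ takes $S$-integral values on $R$ (see
\cite[Section 3]{Le}). Except in Corollary \ref{C1}, we assume that
$R\subset X(k')$.

\vskip0.2cm\noindent
{\bf 2.2 Height functions.} For a finite set $F\subset K^*$, write
$$|F|_{\max}=\max_{f\in F}|f|,\qquad \lambda_F=\log^+|F|_{\max}.$$

In the \emph{arithmetic case} we consider a point $P$ of a $(D,S)$-integral set
$R$. Let $|\cdot|_v$ extend the usual absolute value of $\Q$ below $v$, and put
$d_v=[k'_v:\Q_v]/[k':\Q]$. For an expression $\Phi$ in the absolute values of
rational functions, we set
$$\int\Phi=\sum_{v\in S}d_v\Phi_v(P),\qquad
N(F)=\sum_{v\notin S}d_v\lambda_{F,v}(P).$$

In the \emph{analytic case} we consider a holomorphic map
$\gamma:\C\to X\setminus D$ and a radius $r\ge1$. Then $\int\Phi$ denotes the
mean of $\Phi\circ\gamma$ on the circle $|z|=r$. We let $N(F)$ be the counting
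function of the maximum of the pole divisors of the functions $f\circ\gamma$,
$f\in F$.

In both cases we put
$$p(F)=\int\lambda_F,\qquad h(F)=p(F)+N(F).$$
Thus $h$ is the Weil height or the Nevanlinna characteristic. The functions
$p,N,h$ are nonnegative, and they are subadditive with respect to unions and
products. Moreover,
\begin{equation}\label{E1}
N(F)=O(1)\quad\text{if the elements of $F$ are regular on }X\setminus D.
\end{equation}

We write $\|$ in front of an inequality if there is a proper closed subset
$Z\subset X$, independent of $k',S,R$ and $\gamma$, with the following
property. In the arithmetic case the inequality holds on $R\setminus Z$. In the
analytic case it holds for every $\gamma$ with $\gamma(\C)\not\subset Z$ and
all $r$ outside a set of finite measure. The terms $O(1)$ may depend on
$k',S,R$ or $\gamma$, but the constants called $C,C_1,\dots$ do not. The set
$Z$ always includes the zeros and poles of the finitely many functions under
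consideration.

The rules $h(f+g)\le h(f)+h(g)+O(1)$ and $h(1/f)=h(f)+O(1)$ give
\begin{equation}\label{E2}
\|\quad h(G)\le Ch(F)+O(1)\quad\text{for every finite set }G\subset k(F)^*.
\end{equation}

We say that an inequality holds \emph{pointwise} if it holds at all points of
$X(k')$ outside a fixed proper closed subset, for each absolute value used
above, with $O(1)$ depending only on the absolute value. Here $k'=\C$ in the
analytic case. A pointwise inequality may be integrated.

\vskip0.2cm\noindent
{\bf 2.3 The subspace theorem and Cartan's theorem.} We use these theorems with
the uniform exceptional sets given by P. Vojta.

\begin{theorem}[see \cite{Vo89,Vo97}]\label{SMT}
Let $\mathcal G$ be a finite set of bases of the space of linear forms on
$\P^{w-1}_k$. There is a finite union of hyperplanes $Z_0$, depending only on
$\mathcal G$, such that for every $\epsilon>0$,
$$\int\max_{G\in\mathcal G}\sum_{L\in G}\log\frac{|x|_{\max}}{|L(x)|}
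\le(w+\epsilon)h_{\P}(x)+O(1).$$
In the arithmetic case this holds for all $k'$, $S$ and
$x\in\P^{w-1}(k')\setminus Z_0$, and $h_{\P}$ is the projective height. In the
analytic case it holds for every holomorphic curve $x$ not contained in $Z_0$
and all $r$ outside a set of finite measure, and $h_{\P}$ is Cartan's
characteristic function.
\end{theorem}

\begin{corollary}\label{SMT2}
Let $W\subset K$ be a $k$-vector space of finite dimension $w\ge2$ with a basis
$\Psi$, and let $\mathcal G$ be a finite set of bases of $W$. For every
$\epsilon>0$,
$$\|\quad-\int\min_{G\in\mathcal G}\sum_{g\in G}\log|g|\le
wN(\Psi)+\epsilon h(\Psi)+O(1).$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{SMT} to the rational map $X\dashrightarrow\P^{w-1}$ given by
$\Psi$. Its image lies in no hyperplane, so the preimage of $Z_0$ is not dense.
It remains to note that
$$h_{\P}(\Psi)\le\int\log|\Psi|_{\max}+N(\Psi)+O(1)\le h(\Psi)+O(1).
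\qedhere$$
\end{proof}

\noindent
{\bf 2.4 Blocks and their multiplicity.} A \emph{block} is a finite subset of
$K^*$ containing $1$. Given a finite family of blocks $F_i$, we write
$\lambda_i=\lambda_{F_i}$, $h_i=h(F_i)$ and $K_J=k(F_j:j\in J)$. For disjoint
index sets $I$ and $J$, we define
$$\mu(I|J)=\max_{\cO}\ \#\{i\in I:\ F_i\not\subset\cO\},$$
where $\cO$ runs over the valuation rings of $K$, of any rank, which contain
$K_J$. We put $\mu(I)=\mu(I|\emptyset)$.

We shall use the following standard facts \cite[Section 10]{Ma}. A proper ideal
of a subring of a field lies in the maximal ideal of a valuation ring of the
field containing that subring. Valuation rings extend to any larger field. The
preimage of a valuation ring of the residue field of a valuation ring is again
a valuation ring.

\begin{lemma}\label{Lsup}
We have $\mu(I\cup J)\ge\mu(I|J)+\mu(J)$.
\end{lemma}

\begin{proof}
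Let $\cO_1\supset K_J$ attain $\mu(I|J)$ and let $\cO_0$ attain $\mu(J)$.
Extend $\cO_0\cap K_J$ to a valuation ring of the residue field of $\cO_1$, and
let $\cO\subset\cO_1$ be its preimage. Then $\cO\cap K_J=\cO_0\cap K_J$. So
$\cO$ fails to contain each $F_i$ $(i\in I)$ not contained in $\cO_1$, and each
$F_j$ $(j\in J)$ not contained in $\cO_0$.
\end{proof}

\begin{lemma}\label{Lpos}
Let $\mu=\mu(I|J)$. There is a finite set $B\subset K_J^*$ such that, for any
fixed positive numbers $\alpha_i$, pointwise
$$\sum_{i\in I}\alpha_i\lambda_i\le\mu\max_{i\in I}\alpha_i\lambda_i
+\Bigl(\sum_{i\in I}\alpha_i\Bigr)\lambda_B+O(1).$$
\end{lemma}

\begin{proof}
Take $I'\subset I$ with $\#I'=\mu+1$, and $f_i\in F_i$ for $i\in I'$. The
elements $1/f_i$ generate the unit ideal of $K_J[1/f_i:i\in I']$, since
otherwise some valuation ring containing $K_J$ would contain none of the $f_i$.
Hence $1=A((1/f_i)_{i\in I'})$ for a polynomial $A$ over $K_J$ without constant
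term. Let $B$ consist of $1$ and the nonzero coefficients of these polynomials,
for all choices of $I'$ and $(f_i)$.

At a point where $\lambda_i=\log|f_i|$ for $i\in I'$, we have all $|f_i|\ge1$,
and the relation gives $\min_{i\in I'}\lambda_i\le\lambda_B+O(1)$. Thus all but
at most $\mu$ of the $\lambda_i$ are bounded by $\lambda_B+O(1)$.
\end{proof}

\noindent
{\bf 2.5 Two further results.} The first is the asymptotic Riemann--Roch
theorem \cite[Corollary 1.4.41]{La}. If $Y$ is a projective scheme of dimension
$l$ over a field, $M$ is a nef divisor and $E$ is a Cartier divisor, then
\begin{equation}\label{RR}
h^0(Y,uM+E)=\frac{(M^l\cdot Y)}{l!}u^l+O(u^{l-1})\qquad(u\to\infty).
\end{equation}
The second is due to D. Gale.

\begin{lemma}[see \cite{Ga}]\label{Gale}
For all integers $\kappa,l\ge1$ there are $2l+\kappa-1$ vectors
$u_i\in\R^\kappa$ such that, for each $y\ne0$, at least $l$ indices $i$ satisfy
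$\langle y,u_i\rangle>0$.
\end{lemma}

\section{Proof of main theorems}

We keep the notation of Section 2. We begin with the replacement lemma, whose
triangular form resembles that of \cite[Lemma 3.1]{Qu}. The dimension count in its
proof is of the kind used in \cite{CZ04,Le}.

\begin{lemma}\label{L1}
Let $W\subset K$ be a $k$-vector space with an ordered basis
$\psi_1,\dots,\psi_w$. Let $f\in K^*$ and $\delta>0$ satisfy
$\dim (W+fW)/W\le\delta$. For $1\le t\le w$ put
$$s_t=\Bigl\lceil\frac{w+t}{2}\Bigr\rceil,\qquad
j_t=\Bigl\lfloor\frac{s_t-t}{\delta}\Bigr\rfloor .$$
Then $W$ has a basis of the form
$$g_t=f^{-j_t}\sum_{s=1}^{s_t}c_{ts}\psi_s,\qquad c_{ts}\in k,\quad
t=1,\dots,w.$$
Moreover, wherever $|\psi_1|\le\cdots\le|\psi_w|$ and $|f|\ge1$, we have
pointwise
\begin{equation}\label{E3}
\sum_{t=1}^w\log|g_t|\le2\sum_{s=1}^w\log^+|\psi_s|
-\Bigl(\frac{w(w-1)}{4\delta}-w\Bigr)\log|f|+O(1).
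\end{equation}
\end{lemma}

\begin{proof}
Put $W_j=W+f^{-1}W+\cdots+f^{-j}W$. The space $W_j/W_{j-1}$ is a quotient of
$$f^{-j}W/(f^{-j}W\cap f^{1-j}W)\cong W/(W\cap fW).$$
Since $\dim fW=\dim W$, the latter space has the same dimension as $(W+fW)/W$.
Hence $\dim W_j/W\le j\delta$. The linear map
$$k^{s_t}\longrightarrow W_{j_t}/W,\qquad
(c_s)\longmapsto f^{-j_t}\sum_{s\le s_t}c_s\psi_s,$$
therefore has a kernel of dimension at least $s_t-j_t\delta\ge t$. So the
elements of $W$ of the form required for $g_t$ make up a space of dimension at
least $t$. We choose $g_t$ in this space outside the span of
$g_1,\dots,g_{t-1}$.

At a point as in the statement, the triangular form gives
$$\log|g_t|\le\log^+|\psi_{s_t}|-j_t\log|f|+O(1).$$
Each integer occurs at most twice among the $s_t$, and
$$\sum_{t=1}^wj_t\ge\sum_{t=1}^w\Bigl(\frac{w-t}{2\delta}-1\Bigr)
=\frac{w(w-1)}{4\delta}-w.$$
Summing over $t$, we get (\ref{E3}).
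\end{proof}

Next we construct the space to which Lemma \ref{L1} will be applied. The second
step of the proof uses the device of N. Steinmetz \cite{St} for moving targets.

\begin{lemma}\label{L2}
Let $I,J$ be disjoint index sets with $\mu=\mu(I|J)\ge1$, and let
$F=\bigcup_{i\in I}F_i$. There are numbers $e_i\ge0$ $(i\in I)$ with
$$\sum_{i\in I}e_i\le n\mu$$
and a finite set $\mathcal X\subset K_{I\cup J}^*$ with the following property.
For every $\epsilon>0$ and every sufficiently large integer $u$, there are a
finite set $\mathcal L\subset K_J^*$ and a $k$-vector space $W\subset K$ of
finite dimension $w\ge u$, with a basis $\Psi$, such that:
\begin{itemize}
\item[(i)] each $\psi\in\Psi$ is the product of an element of $\mathcal L$, an
element of $\mathcal X$ and $d(\psi)\le u$ elements of $F$, where
$$\sum_{\psi\in\Psi}d(\psi)\le\Bigl(\frac n{n+1}+\epsilon\Bigr)uw;$$
\item[(ii)] $\dim(W+fW)/W\le(e_i+\epsilon)w/u$ for all $i\in I$ and
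$f\in F_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Step 1. We first work over the field $K_J$. Let $l\le n$ be the transcendence
degree of $K_J(F)$ over $K_J$. A valuation ring containing $K_J$ contains every
element algebraic over $K_J$. Since $\mu\ge1$, we conclude that $l\ge1$.

Let $Y$ be a normal projective model of $K_J(F)$ over $K_J$ on which the maps
to projective spaces defined by $F$ and by the $F_i$ are morphisms. Pulling
back the hyperplanes corresponding to the element $1$, we get effective Cartier
divisors $M$ and $E_i$. For every prime divisor $\Gamma$ of $Y$,
$$\operatorname{ord}_\Gamma E_i=\max_{f\in F_i}(-\operatorname{ord}_\Gamma f),
\qquad
\operatorname{ord}_\Gamma M=\max_{i\in I}\operatorname{ord}_\Gamma E_i .$$
The valuation $\operatorname{ord}_\Gamma$ is trivial on $K_J$ and extends to
$K$. So at most $\mu$ of the $E_i$ contain $\Gamma$, and therefore
\begin{equation}\label{E4}
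\sum_{i\in I}E_i\le\mu M .
\end{equation}
The divisor $M$ is base point free. It is also big, because $F$ generates the
function field. Put
$$e_i=l\,\frac{E_i\cdot M^{l-1}}{M^l}\ge0 .$$
By (\ref{E4}), we have $\sum_ie_i\le l\mu\le n\mu$.

Let $V_j=H^0(Y,jM)\subset K_J(F)$ and $w_j=\dim_{K_J}V_j$. These spaces
increase with $j$. Also $w_j>j$, since $V_j$ contains the first $j+1$ powers of
a transcendental element of $F$. For $f\in F_i$ we have
$V_u+fV_u\subset H^0(Y,uM+E_i)$. Restricting to $E_i$, and applying (\ref{RR})
to $E_i$ and to $Y$, we obtain
\begin{equation}\label{E5}
\delta_f:=\dim_{K_J}(V_u+fV_u)/V_u\le h^0(E_i,uM+E_i)=(e_i+o(1))\frac{w_u}{u}.
\end{equation}

By Serre's theorem, $\bigoplus_jV_j$ is a finite module over the polynomial
ring whose variables, of degree one, correspond to the elements of $F$. So
there is $u_0$ such that $F\cdot V_j$ spans $V_{j+1}$ for all $j\ge u_0$. Let
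$\mathcal X$ be a basis of $V_{u_0}$. Extend it successively to bases of
$V_{u_0+1},\dots,V_u$, adding at stage $j$ only products of an element of
$\mathcal X$ with $j-u_0$ elements of $F$. We get a basis
$\phi_1,\dots,\phi_{w_u}$ of $V_u$. By (\ref{RR}), the total number of factors
from $F$ in this basis is at most
\begin{equation}\label{E6}
\sum_{j=u_0+1}^uj(w_j-w_{j-1})\le uw_u-\sum_{j=u_0}^{u-1}w_j
=\Bigl(\frac l{l+1}+o(1)\Bigr)uw_u .
\end{equation}

Step 2. We now pass to the field $k$. Fix $u$ so large that the terms $o(1)$ in
(\ref{E5}) and (\ref{E6}) are at most $\epsilon/2$. For each $f\in F$, extend
$(\phi_a)$ to a basis of $V_u+fV_u$, and expand all the $f\phi_a$ in that
basis. Let $A\subset K_J$ be the $k$-span of $1$ and of all the coefficients
which occur. Let $A^t$ be the $k$-span of the products of $t$ elements of $A$.
Since $\dim_kA^t$ is a polynomial in $t$ for large $t$, we may choose $t$ with
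$$\dim_kA^{t+1}\le\Bigl(1+\frac{\epsilon}{4u}\Bigr)\dim_kA^t .$$
Let $\mathcal L$ be a basis of $A^t$, and put
$$W=\bigoplus_aA^t\phi_a,\qquad
\Psi=\{\ell\phi_a:\ \ell\in\mathcal L,\ 1\le a\le w_u\}.$$
Then $w=w_u\dim_kA^t\ge u$, and (i) follows from (\ref{E6}). The space $W+fW$
lies in the span, with coefficients in $A^{t+1}$, of the chosen basis of
$V_u+fV_u$. As $\delta_f\le w_u$, this gives
\begin{align*}
\dim_k(W+fW)/W&\le(w_u+\delta_f)\dim_kA^{t+1}-w_u\dim_kA^t\\
&\le\Bigl(\delta_f+\frac{\epsilon w_u}{2u}\Bigr)\dim_kA^t .
\end{align*}
Together with (\ref{E5}), this proves (ii).
\end{proof}

The two lemmas show that the heights of too many blocks cannot be nearly equal,
unless the height of the base field $K_J$ is comparable to them.

\begin{proposition}\label{P1}
Let the blocks $F_i$ consist of functions regular on $X\setminus D$. Let $I,J$
be disjoint index sets with $\#I>\theta(n)\mu(I|J)$. There is $\tau\in(0,1)$
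such that, for any positive integers $a_i$ $(i\in I)$, there is a constant $C$
with
$$\|\quad\min_{i\in I}a_ih_i\le(1-\tau)\max_{i\in I}a_ih_i
+C\sum_{j\in J}h_j+O(1).$$
\end{proposition}

\begin{proof}
Put $\mu=\mu(I|J)$ and $b=\#I$. We shall choose $\tau$ depending only on
$b,\mu,n$. Replacing $F_i$ by $\{f^{a_i}:f\in F_i\}$ for $i\in I$ multiplies
$h_i$ by $a_i$ and does not change $\mu$. So we may assume that all $a_i=1$.
Write
$$H=\max_{i\in I}h_i,\qquad H_0=\sum_{j\in J}h_j .$$
Integrating Lemma \ref{Lpos} and using (\ref{E1}) and (\ref{E2}), we get, for
any fixed $\alpha_i>0$,
\begin{equation}\label{E7}
\|\quad\sum_{i\in I}\alpha_ih_i\le\mu\int\max_{i\in I}\alpha_i\lambda_i
+CH_0+O(1).
\end{equation}
If $\mu=0$, this proves the assertion with $\tau=1/2$. Assume from now on that
$\mu\ge1$.

The hypothesis $b>\theta(n)\mu$ means that $b^2/(4n\mu^2)>2n/(n+1)$. Hence we
may fix $\epsilon>0$ and $\tau\in(0,1)$ such that
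\begin{equation}\label{E8}
\frac{2n}{n+1}+4\epsilon\le(1-\tau)\,\frac{b^2}{4\mu(n\mu+2\epsilon b)} .
\end{equation}
Let $e_i$ and $\mathcal X$ be given by Lemma \ref{L2}, and put
$\alpha_i=1/(e_i+2\epsilon)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E9}
\sum_{i\in I}\alpha_i\ge\frac{b^2}{n\mu+2\epsilon b}.
\end{equation}
By (\ref{E2}), there is a constant $C_1$ such that
$$\|\quad h(\mathcal X)\le C_1(H+H_0)+O(1).$$
The set $\mathcal X$, and hence $C_1$, is independent of $u$. We fix $u$ so
large that Lemma \ref{L2} applies, that $3C_1\le\epsilon u$, and that
\begin{equation}\label{E10}
\frac{1-1/u}{4(e_i+\epsilon)}-\frac1u\ge\frac{\alpha_i}{4}\qquad(i\in I).
\end{equation}
Let $W,\Psi,\mathcal L$ be as in that lemma.

For every ordering of $\Psi$, every $i\in I$ and every $f\in F_i$, apply Lemma
\ref{L1} with $\delta=(e_i+\epsilon)w/u$. This gives a finite set $\mathcal G$
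of bases of $W$. Since $w\ge u$, (\ref{E10}) yields
$$\frac{w(w-1)}{4\delta}-w\ge\frac{uw\alpha_i}{4}.$$
Given a point and an absolute value, order $\Psi$ by increasing size. Choose
$i$ with $\alpha_i\lambda_i$ maximal, and $f\in F_i$ with
$\log|f|=\lambda_i\ge0$. Then (\ref{E3}) shows that pointwise
$$\min_{G\in\mathcal G}\sum_{g\in G}\log|g|\le
2\sum_{\psi\in\Psi}\log^+|\psi|-\frac{uw}4\max_{i\in I}\alpha_i\lambda_i+O(1).$$
We integrate this and apply Corollary \ref{SMT2}. For every $\epsilon'>0$,
\begin{equation}\label{E11}
\|\quad\frac{uw}4\int\max_{i\in I}\alpha_i\lambda_i\le
2\sum_{\psi\in\Psi}p(\psi)+wN(\Psi)+\epsilon'h(\Psi)+O(1).
\end{equation}

We now bound the right hand side. By Lemma \ref{L2}(i) and (\ref{E1}),
\begin{align*}
\sum_{\psi\in\Psi}p(\psi)&\le\Bigl(\frac n{n+1}+\epsilon\Bigr)uwH
+w\bigl(h(\mathcal X)+h(\mathcal L)\bigr),\\
N(\Psi)&\le h(\mathcal X)+h(\mathcal L)+O(1).
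\end{align*}
By (\ref{E2}), we also have
$$\|\quad h(\mathcal L)\le C_2H_0+O(1),\qquad h(\Psi)\le C_3(H+H_0)+O(1).$$
Choose $\epsilon'$ with $\epsilon'C_3\le\epsilon uw$. The terms
$h(\mathcal X)$ contribute at most $3wC_1\le\epsilon uw$ to the coefficient of
$H$. Dividing (\ref{E11}) by $uw$, we therefore obtain
$$\|\quad\frac14\int\max_{i\in I}\alpha_i\lambda_i\le
\Bigl(\frac{2n}{n+1}+4\epsilon\Bigr)H+C_4H_0+O(1).$$
Combining this with (\ref{E7}) and (\ref{E9}), we get
$$\|\quad\frac{b^2}{4\mu(n\mu+2\epsilon b)}\min_{i\in I}h_i\le
\Bigl(\frac{2n}{n+1}+4\epsilon\Bigr)H+C_5H_0+O(1).$$
The proposition now follows from (\ref{E8}).
\end{proof}

\begin{proof}[{\sc Proof of Theorem \ref{T1}}]
In (a) and (b) we may assume that $X$ is normal. Indeed, the normalization is
an isomorphism outside a proper closed subset of $X$. Integral points outside
that subset lift to it, and so do entire curves not contained in the subset.
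The hypotheses are preserved under pull-back.

We shall use blocks $F_i\subset H^0(X,lD_i)\subset K$ for a suitable $l\ge1$.
Their elements are regular on $X\setminus D_i$. A valuation ring
$\cO\supset k$ of $K$ has a centre $x\in X$, and $F_i\subset\cO$ whenever
$x\notin D_i$. Hence
\begin{equation}\label{E12}
\theta(n)\,\mu(\{1,\dots,q\})\le\theta(n)m<q .
\end{equation}

Step 1. Let $Q\subset\{1,\dots,q\}$ be nonempty, and put
$$\Delta=\{\eta\in[0,1]^Q:\ \max_i\eta_i=1\},\qquad
\mathbf h=(h_i)_{i\in Q},\qquad |\mathbf h|=\max_{i\in Q}h_i .$$
Let $\Delta'\subset\Delta$ be compact. Suppose that
\begin{equation}\label{E13}
\#I>\theta(n)\,\mu(I|Q\setminus I)
\end{equation}
whenever $I=\{i:\eta_i>0\}$ for some $\eta\in\Delta'$. We claim that
\begin{equation}\label{E14}
\|\quad|\mathbf h|=O(1)\quad\text{whenever }\mathbf h\ne0\text{ and }
\mathbf h/|\mathbf h|\in\Delta' .
\end{equation}

Fix $\eta\in\Delta'$ with support $I$. Let $\tau$ be given by Proposition
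\ref{P1} for $I$ and $J=Q\setminus I$. Choose positive integers $a_i$ with
$$\min_{i\in I}a_i\eta_i>(1-\tau)\max_{i\in I}a_i\eta_i .$$
With the corresponding constant $C$, the function
$$\Phi_\eta(x)=\min_{i\in I}a_ix_i-(1-\tau)\max_{i\in I}a_ix_i
-C\sum_{j\in J}x_j$$
is continuous, positively homogeneous and positive at $\eta$. So it is at least
some $c_\eta>0$ on a neighbourhood of $\eta$. The proposition says that
$\|\ \Phi_\eta(\mathbf h)\le O(1)$. Hence $\|\ c_\eta|\mathbf h|\le O(1)$
whenever $\mathbf h/|\mathbf h|$ lies in that neighbourhood. Finitely many of
these neighbourhoods cover $\Delta'$, and (\ref{E14}) follows.

Step 2. We prove (a). Take $F_i=\{1,f_i\}$ with $f_i$ nonconstant. By
(\ref{E12}), there is a minimal set $Q$ with $\#Q>\theta(n)\mu(Q)$, and it is
nonempty. Let $I\subset Q$ be nonempty. By minimality,
$\#(Q\setminus I)\le\theta(n)\mu(Q\setminus I)$. Hence Lemma \ref{Lsup} gives
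$$\#I>\theta(n)\bigl(\mu(Q)-\mu(Q\setminus I)\bigr)\ge
\theta(n)\,\mu(I|Q\setminus I).$$
Thus Step 1 applies with $\Delta'=\Delta$, and $\|\ h(f_i)=O(1)$ for $i\in Q$.

In the arithmetic case, Northcott's theorem shows that $f_i$ takes finitely
many values on $R\setminus Z$. So $R$ is not Zariski dense. In the analytic
case, either $\gamma(\C)\subset Z$, or $f_i\circ\gamma$ has bounded
characteristic and is constant. So $\gamma$ is not Zariski dense.

Step 3. We prove (b). Choose $F_i$ to generate $K$ over $k$, which is possible
since $D_i$ is big. Let $Q=\{1,\dots,q\}$. By (\ref{E2}), there is $C\ge1$ with
$\|\ h_j\le Ch_i+O(1)$ for all $i,j$. Therefore, off a fixed proper closed
subset, either $|\mathbf h|=O(1)$ or $\mathbf h/|\mathbf h|$ lies in
$$\Delta'=\Delta\cap[1/(2C),1]^Q .$$
Every point of $\Delta'$ has support $Q$, so (\ref{E13}) holds by (\ref{E12}).
Step 1 now gives $\|\ h_1=O(1)$, with an exceptional set $Z$ independent of
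$k',S,R$ and $\gamma$. Enlarge $Z$ so that the map defined by $F_1$ is
injective on $X\setminus Z$. Then $R\setminus Z$ is finite by Northcott's
theorem, and every $\gamma$ with $\gamma(\C)\not\subset Z$ is constant.

Step 4. We prove (c). Let $R\subset X(k')$ be an infinite set of integral
points. Its Zariski closure has an irreducible component $Y$ of positive
dimension. The set $R\cap Y$ is dense in $Y$, so $Y$ is geometrically integral
and is not contained in $D$. The divisors $D_i|_Y$ are ample and in
$m$-subgeneral position, and $q>\theta(\dim Y)m$. This contradicts (a).
\end{proof}

\begin{proof}[{\sc Proof of Corollary \ref{C1}}]
It suffices to treat points of a fixed degree $e\le d$. Let $X^{(e)}$ be the
$e$-th symmetric power of $X$. It is a projective variety of dimension $en$.
The divisor $\sum_{j=1}^e\mathrm{pr}_j^*D_i$ on $X^e$ descends to an effective
Cartier divisor $D_i^{(e)}$ on $X^{(e)}$. Indeed, if $g$ defines $D_i$ on an
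open set containing $x_1,\dots,x_e$, then $\prod_j\mathrm{pr}_j^*g$ is a
symmetric local equation near $(x_1,\dots,x_e)$. The divisor $D_i^{(e)}$ is
ample, because its pull-back to $X^e$ is ample. At most $em$ of the
$D_i^{(e)}$ pass through any point.

Sending a point of degree $e$ to the set of its conjugates gives a
finite-to-one map to $X^{(e)}(k)$. By the functoriality of Weil functions, this
map takes $(D,S)$-integral sets to $(\sum_iD_i^{(e)},S)$-integral sets. As
$q>em\,\theta(en)$, these are finite by Theorem \ref{T1}(c).
\end{proof}

\begin{proof}[{\sc Proof of Theorem \ref{T2}}]
(a) It is enough to treat $n=\kappa$, since we may then take the product with
$\P^{n-\kappa}$. Put $l=m-\kappa+1$, so that $q=2l+\kappa-1$ and $q-l=m$. Let
$u_1,\dots,u_q$ be given by Lemma \ref{Gale}. By compactness there is $c>0$
such that every unit vector $y$ satisfies $\langle y,u_i\rangle\ge c$ for at
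least $l$ indices $i$.

For each $i$, choose a basis $B_i$ of $\Q^\kappa$ whose vectors are at distance
less than $c$ from $u_i$. After scaling we may assume that
$B_i\subset\Z^\kappa$. Let $P_i$ be the convex hull of $B_i\cup\{0\}$, and put
$$\varphi_i(y)=-\min_{u\in P_i}\langle y,u\rangle\ge0 .$$
For each $y$, at least $l$ of the numbers $\varphi_i(y)$ vanish. So at most $m$
of them are positive.

We use standard facts on toric varieties \cite[Chapters 6 and 11]{CLS}. Choose
a smooth projective fan which refines the normal fans of all the $P_i$, and let
$X$ be its toric variety. For a ray $\rho$, let $y_\rho$ be its primitive
generator and $X_\rho$ the corresponding prime divisor. Put
$$D_i=\sum_\rho\varphi_i(y_\rho)X_\rho .$$
This divisor is effective and base point free, with polytope $P_i$. It is big,
since $\dim P_i=\kappa$.

A point in the orbit of a cone $\sigma$ lies on $X_\rho$ exactly when
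$\rho\subset\sigma$. The function $\varphi_i$ is linear and nonnegative on
$\sigma$. Hence the point lies on $D_i$ exactly when
$\varphi_i(\sum_{\rho\subset\sigma}y_\rho)>0$, and this happens for at most $m$
indices. So the $D_i$ are in $m$-subgeneral position.

Finally, $X\setminus D$ contains $\G^n$. It therefore contains the Zariski
dense integral set $\G^n(\Z[1/2])$ and the Zariski dense entire curve
$z\mapsto(e^z,e^{z^2},\dots,e^{z^n})$.

(b) We may assume that $q\ge\kappa$. A dominant morphism from $\G^s$ lifts to
the normalization, so we may also assume that $X$ is normal. The functions in
$\bigcup_{l\ge1}H^0(X,lD_i)$ pull back to Laurent polynomials. Let
$A_i\subset\Z^s$ be the set of exponents which occur in them. These functions
generate a field of transcendence degree at least $\kappa$, so $A_i$ spans a
space of dimension at least $\kappa$.

Choose linearly independent vectors $u_i\in A_i$ for $i<\kappa$, and let $E$ be
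their span. For $i\ge\kappa$ choose $u_i\in A_i\setminus E$. Take $y_0\perp E$
with $\langle y_0,u_i\rangle\ne0$ for all $i\ge\kappa$. Take $y_1$ with
$\langle y_1,u_i\rangle<0$ for all $i<\kappa$. Put $y_\pm=y_1\pm ty_0$ with $t$
large. Then $\langle y_\pm,u_i\rangle<0$ for both signs if $i<\kappa$, and for
one sign if $i\ge\kappa$.

For $y\in\R^s$, consider the monomial valuation
$$\sum_uc_ux^u\longmapsto\min_{c_u\ne0}\langle y,u\rangle,$$
restricted to $\C(X)$. If $\langle y,u_i\rangle<0$, it is negative on a
function which is regular on $X\setminus D_i$. Its centre on $X$ then lies on
$D_i$. Counting the divisors through the centres for $y_+$ and $y_-$, we obtain
$$2m\ge2(\kappa-1)+(q-\kappa+1)=q+\kappa-1 .$$
This proves (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au09} P. Autissier, \emph{G\'eom\'etrie, points entiers et courbes
enti\`eres}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 221--239.

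\bibitem{Au11} P. Autissier, \emph{Sur la non-densit\'e des points entiers},
Duke Math. J. \textbf{158} (2011), 13--27.

\bibitem{CZ02} P. Corvaja and U. Zannier, \emph{A subspace theorem approach to
integral points on curves}, C. R. Math. Acad. Sci. Paris \textbf{334} (2002),
267--271.

\bibitem{CZ04} P. Corvaja and U. Zannier, \emph{On integral points on
surfaces}, Ann. of Math. (2) \textbf{160} (2004), 705--726.

\bibitem{CLS} D. Cox, J. Little and H. Schenck, \emph{Toric varieties}, Grad.
Stud. Math. 124, Amer. Math. Soc., 2011.

\bibitem{Ga} D. Gale, \emph{Neighboring vertices on a convex polyhedron}, in:
Linear inequalities and related systems, Ann. of Math. Stud. 38, Princeton
Univ. Press, 1956, 255--263.

\bibitem{HL} G. Heier and A. Levin, \emph{On the degeneracy of integral points
and entire curves in the complement of nef effective divisors}, J. Number
Theory \textbf{217} (2020), 301--319.

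\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

\bibitem{Le} A. Levin, \emph{Generalizations of Siegel's and Picard's
theorems}, Ann. of Math. (2) \textbf{170} (2009), 609--655;
arXiv:math/0503699.

\bibitem{Ma} H. Matsumura, \emph{Commutative ring theory}, Cambridge Univ.
Press, 1986.

\bibitem{NW} J. Noguchi and J. Winkelmann, \emph{Holomorphic curves and
integral points off divisors}, Math. Z. \textbf{239} (2002), 593--610.

\bibitem{Qu} S. D. Quang, \emph{Degeneracy second main theorems for meromorphic
mappings into projective varieties with hypersurfaces}, Trans. Amer. Math. Soc.
\textbf{371} (2019), 2431--2453.

\bibitem{St} N. Steinmetz, \emph{Eine Verallgemeinerung des zweiten
Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. \textbf{368} (1986),
134--141.

\bibitem{Vo87} P. Vojta, \emph{Diophantine approximations and value
distribution theory}, Lecture Notes in Math. 1239, Springer, 1987.

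\bibitem{Vo89} P. Vojta, \emph{A refinement of Schmidt's subspace theorem},
Amer. J. Math. \textbf{111} (1989), 489--518.

\bibitem{Vo97} P. Vojta, \emph{On Cartan's theorem and Cartan's conjecture},
Amer. J. Math. \textbf{119} (1997), 1--17.

\end{thebibliography}

\end{document}
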